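\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Poly}{\mathrm{Poly}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\epsilon}{\varepsilon}

\title[Irreducibility of parabolic curves]{Irreducibility and singularities of the parabolic curves $\mathrm{Per}_n(1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $n$, the curve $\Per_n(1)$ of cubic polynomials with a cycle of exact period $n$ and multiplier $1$ is irreducible. The same holds for biquadratic polynomials when $n$ is odd. In particular, all the parabolic arcs of a given period of the tricorn lie on one irreducible algebraic curve. The proof approaches $\Per_n(1)$ through maps for which a periodic ray ends at a critical point.

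We also describe the singularities of $\Per_n(1)$ away from the satellite locus, and deduce that the critical Ecalle height parametrization of every parabolic arc of every multicorn is non-singular.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Poly_d$ be the family of monic centered polynomials of degree $d$, and let
\[
\F_d=\{P_{a,b}(z)=(z^d+a)^d+b:\ a,b\in\C\}.
\]
The maps of $\F_2$ are called \emph{biquadratic}. The second iterate of $\overline z^d+c$ is $P_{\overline c,c}$, so the multicorn of degree $d$ is a real slice of the connectedness locus of $\F_d$. In each of these families, periodic orbits are born along the following algebraic hypersurfaces.

\begin{definition}[Parabolic Locus]
$\Per_n(1)$ is the closure of the set of maps having a cycle of exact period $n$ and multiplier $1$.
\end{definition}

The discriminant of $f^{\circ n}(z)-z$ vanishes on $\Per_n(1)$. It also vanishes on the \emph{satellite locus}, where $f^{\circ n}$ has a multiple fixed point of period less than $n$.

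Milnor introduced the curves $\Per_n(\lambda)$ of cubic polynomials with an $n$-cycle of multiplier $\lambda$ in \cite{M2}, and asked in \cite{M3} whether the curve of cubics with a critical point of period $n$ is irreducible. Arfeux and Kiwi \cite{AK} proved that it is. Ingram \cite{In} had proved irreducibility for generic $\lambda$. Neither result applies to $\lambda=1$, where the curves $\Per_n(\lambda)$ break up into $\Per_n(1)$ and several satellite curves. Our main theorem says that the primitive part stays in one piece.

\begin{theorem}[Irreducibility For Cubic Polynomials]\label{cubic}
For every $n\ge1$, the curve $\Per_n(1)\subset\Poly_3$ is irreducible.
\end{theorem}

The boundary of a hyperbolic component of odd period $n$ of a multicorn consists of finitely many cusps and real-analytic \emph{parabolic arcs}. Mukherjee \cite{Mu} complexified these arcs inside $\Per_n(1)\subset\F_d$, used this to prove that the Hausdorff dimension of the Julia set is real-analytic along them, and asked for an understanding of the topology and the singularities of $\Per_n(1)$. For the tricorn, all the complexified arcs of period $n$ turn out to be parts of the same curve.

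\begin{theorem}[Irreducibility For Biquadratic Polynomials]\label{biquad}
For every odd $n$, the curve $\Per_n(1)\subset\F_2$ is irreducible. In particular, a polynomial in $c$ and $\overline c$ that vanishes on one parabolic arc of period $n$ of the tricorn vanishes on all of them.
\end{theorem}

The proofs need the local structure of $\Per_n(1)$, which we determine in every degree. Suppose that a point $z^i$ of exact period $n$ of $f$ has multiplier $1$ and $\nu_i$ attracting petals. By the Weierstrass preparation theorem, for $(g,z)$ near $(f,z^i)$,
\begin{equation}\label{weier}
g^{\circ n}(z)-z=(\text{unit})\cdot\Big(w^{\nu_i+1}+\sum_{j=0}^{\nu_i-1}\eta_{i,j}(g)\,w^j\Big),\qquad w=z-z^i(g),
\end{equation}
where $z^i(g)$ and $\eta_{i,j}(g)$ are holomorphic in $g$.

\begin{theorem}[Versal Unfolding]\label{versal}
Let $f$ belong to $\Poly_d$ or $\F_d$, and let $z^1,\dots,z^r$ be such points in distinct cycles. Then the functions $\eta_{i,j}$ are part of a system of local coordinates on the family at $f$.

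Hence, away from the satellite locus, $\Per_n(1)$ is locally a transverse union of discriminants of the polynomials in \eqref{weier}. In $\Poly_3$ and $\F_d$, its singular points away from that locus are ordinary cusps (one cycle with two petals) and nodes (two cycles).
\end{theorem}

This confirms the description of singularities proposed in \cite[\S 6]{Mu}. It also gives the following statement, which was conjectured in \cite[\S 3]{Mu} and obtained there for $d=2$.

\begin{corollary}[Non-singularity of Parabolic Arcs]\label{arcs}
The critical Ecalle height parametrization of any parabolic arc of any multicorn has a nowhere vanishing derivative.
\end{corollary}

Section \ref{background} collects facts about external rays, and Section \ref{sing} proves Theorem \ref{versal}. The main construction occupies Sections \ref{limits} and \ref{connect}. We take maps for which a ray of period $n$ ends at a critical point, and let the potential of this point tend to zero. The limits form connected sets of parabolic maps. Two things could go wrong: such a set could change branch at a node, or it could leave $\Per_n(1)$ along a satellite curve. We show that the first never happens, and give a combinatorial criterion that excludes the second. Theorems \ref{cubic} and \ref{biquad} then become problems about binary words, which are solved in Sections \ref{seccubic} and \ref{secbiquad}.

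Several ingredients come from earlier work. Kneading words, and the idea of lengthening their longest run until a distinguished word is reached, are taken from \cite{AK}. The paths of \cite{AK} cross hyperbolic components, and there are none in $\Per_n(1)$. Lemma \ref{raylimit} adapts part of the work of Petersen and Zakeri \cite{PZ2} to disconnected Julia sets. Theorem \ref{versal} is an instance of Epstein's transversality principle \cite{E}, and we claim no novelty for its method; see also \cite{LSvS,BT}. The use of minimal angles in Section \ref{secbiquad} follows \cite{BT}.

\section{External Rays, Chords and Wringing}\label{background}

We regard $P_{a,b}\in\F_d$ as a self-map $f$ of two copies of the plane:
\[
f(z,0)=(z^d+a,1),\qquad f(z,1)=(z^d+b,0).
\]
Cycles of exact period $n$ of $P_{a,b}$ correspond to cycles of exact period $2n$ of $f$. We put $N=n$ for $\Poly_d$ and $N=2n$ for $\F_d$, and write $F=f^{\circ N}$. \emph{Except in Section \ref{sing}, the family is $\Poly_3$ (so $d=3$) or $\F_2$ (so $d=2$).} Thus $f$ has two critical points, counted with multiplicity.

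Let $K(f)$, $J(f)$, $G$ and $\Phi$ be the filled-in Julia set, the Julia set, the Green function and the B\"ottcher coordinate of $f$. We have $G\circ f=dG$, and we call $G(z)$ the \emph{potential} of $z$. An \emph{angle} is an element of $\R/\Z$ together with a choice of plane. The map $f$ acts on angles by multiplication by $d$, changing the plane if there are two. The \emph{ray} $R_f(\theta)$ is the gradient line of $G$ descending from $\infty$ at angle $\theta$. Either it extends to potential $0$, and is called \emph{smooth}, or it \emph{ends} at an iterated preimage of an escaping critical point. The immediate basin components whose points converge to a parabolic point $z$ are called the \emph{basins at $z$}.

\begin{lemma}\label{facts}
\begin{enumerate}
\item The maps whose critical points have potential at most $s$ form a compact set.
\item A smooth periodic ray lands at a repelling or parabolic point. In the first case it stays smooth under perturbation and lands at the continuation of that point. In the second case the basins at the landing point have the same exact period as the ray.
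\item If $K(f)$ is disconnected, every parabolic periodic point is the landing point of a smooth periodic ray.
\item Parabolic basins are Jordan domains.
\item (Wringing) For $\tau\in\R$ there is a map $f^\tau$ in the family, quasiconformally conjugate to $f=f^0$ by a map that near $\infty$ preserves potentials and adds $\tau G$ to angles. It depends continuously on $\tau$, and $f^\tau\to f$ as $\tau\to0$, uniformly for $f$ in compact sets.
\end{enumerate}
\end{lemma}

\begin{proof}
See \cite{BH} for (1) and (5), \cite[\S 18]{M1} and \cite[Appendices A, B]{GM} for (2), \cite{LP} and \cite[Main Theorem]{PZ1} for (3), and \cite{RY} for (4). For $\F_2$, apply these results to $P_{a,b}$.
\end{proof}

\begin{definition}[Chords]
The \emph{chord} $x$ is the pair of angles $\{x,x+1/d\}$. We say that $f$ \emph{has the chord $x$ at potential $t>0$} if these two rays end at a common simple critical point of potential $t$, whose orbit contains no other critical point. The two rays and this point form a \emph{crosscut} of the plane.
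\end{definition}

Every simple escaping critical point of maximal potential carries a chord. Two chords $x,y$ are \emph{disjoint} if $y-x\in(\frac13,\frac23)$ in the cubic case, and if they lie in different planes in the biquadratic case. Call $(x,y,t,s)$ \emph{admissible} if $x,y$ are disjoint, $0<t\le s$, and, in case $t<s$, no forward image of $x$ is an endpoint of $y$. For polynomials the next lemma is due to Goldberg \cite{G} and Kiwi \cite{Ki}. We give a proof that covers both families.

\begin{lemma}[Prescribing Two Chords]\label{prescribe}
For admissible data there is a unique map $f(x,y,t,s)$ having the chord $x$ at potential $t$ and the chord $y$ at potential $s$. It depends continuously on the data. In the cubic case $f(x,y,t,t)$ extends continuously to $y-x\in\{\frac13,\frac23\}$, symmetrically in $x$ and $y$.
\end{lemma}

\begin{proof}
Let $f,g$ have the same data. The map $\Phi_g^{-1}\circ\Phi_f$ extends conformally along the rays that join the postcritical points to $\infty$. Extend it further to a quasiconformal homeomorphism $h_0$. The chords determine the monodromy of $f$ and $g$, so we can lift repeatedly, $g\circ h_{j+1}=h_j\circ f$, with $h_j=h_0$ near $\infty$ and along those rays. A limit of the $h_j$ is a quasiconformal conjugacy, conformal outside $K(f)$. As $f$ is hyperbolic, $K(f)$ has zero area, and so $f=g$.

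Mark the critical points $c_1,c_2$. For large $j$, the map $f\mapsto(\Phi(f^{\circ j}(c_1)),\Phi(f^{\circ j}(c_2)))$ has compact analytic fibers in $\C^2$. These are finite, so the map is open. Chords persist under perturbation, and hence the set of realized data is open.

Now let realized data converge to admissible $(x,y,t,s)$, and let $f$ be a limit of the corresponding maps. No ray of $f$ ends above potential $s$, so the rays of $y$ end at $c_2$. By admissibility the rays of $x$ do not end above potential $t$, so they end at $c_1$, and $f$ realizes the data. Thus the realized data are also closed, and uniqueness gives continuity. All admissible data can be deformed, by lowering $s$ to $t$ and moving the chords, to the data of $z^3-3a^2z$ or $P_{a,a}$ with $a>0$ large. This proves existence.

If $t=s$ and the two cubic chords acquire a common endpoint, then $c_1=c_2$ in the limit. The limit is the unique map $z^3+c$ with $\Phi(c)=e^{3t+6\pi i x}$.
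\end{proof}

\begin{lemma}[Itineraries]\label{itin}
Let $f=f(x,y,t,s)$. Suppose that the orbits of two periodic angles avoid the endpoints of $x$ and $y$, and are never separated by these chords. Then the two rays are smooth and land at the same point.
\end{lemma}

\begin{proof}
The rays are smooth because none of their images ends at a critical point. Let $S$ be the complement of the rays joining the postcritical points to $\infty$. It is simply connected in each plane, and $f^{-1}(S)\subset S$. Each region cut out by the two crosscuts contains exactly one component of $f^{-1}(S)$. The composition of inverse branches along the common itinerary is a holomorphic self-map of a component of $S$ that fixes both landing points. It is not the identity, so these points coincide.
\end{proof}

\section{Singularities of $\Per_n(1)$}\label{sing}

\begin{proof}[Proof of Theorem \ref{versal}]
A tangent vector to the family at $f$ is a polynomial $\dot f$, of degree at most $d-2$ for $\Poly_d$ and constant in each plane for $\F_d$. It induces
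\[
\frac{\dot F}{F'}=\sum_{l=0}^{N-1}\frac{\xi\circ f^{\circ l}}{(f^{\circ l})'},\qquad \xi=\frac{\dot f}{f'}.
\]
Differentiating \eqref{weier}, we see that it suffices to prove that $\dot f\mapsto(\dot F\bmod (z-z^i)^{\nu_i})_i$ is onto. If it is not, there are polar parts $Q_i$ at $z^i$, of order at most $\nu_i$ and not all zero, such that $\sum_i\Res_{z^i}(Q_i\dot F/F')=0$ for all $\dot f$.

Push $Q_i\,dz^2$ forward by the germs of $f^{\circ l}$ at $z^i$, for $0\le l<N$. Let $Q\neq0$ be the sum of all the resulting polar parts. Then the residues of $Q\xi$ along the cycles add up to zero. Since $Q\xi=O(z^{-2})$ at $\infty$, so do its residues at the critical points. Put
\[
f_*Q(w)=\sum_{f(z)=w}\frac{Q(z)}{f'(z)^2}.
\]
For $\Poly_d$, the vanishing of the residue sum for all $\dot f$ says that $Q/f'$ is holomorphic at the critical points. For $\F_d$ it says that the coefficient of $z^{d-2}$ in $Q$ vanishes at $0$ in each plane. In both cases the critical points contribute no poles to $f_*Q$. Moreover $F(z)=z+O((z-z^i)^{\nu_i+1})$ preserves polar parts of order at most $\nu_i$, so $f_*Q-Q$ has no poles along the cycles. It tends to $0$ at $\infty$, and therefore $f_*Q=Q$.

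Let $V$ be a large disk in each plane, so that $f^{-1}(V)\Subset V$. Let $D$ be the union of the images under $f^{\circ l}$, $0\le l<N$, of the $\epsilon$-disks at the points $z^i$. Then
\[
\int_{V\setminus f(D)}|Q|=\int_{V\setminus f(D)}|f_*Q|\le\int_{f^{-1}(V)\setminus D}|Q|,
\quad\text{so}\quad
\int_{V\setminus f^{-1}(V)}|Q|\le\int_{f(D)\setminus D}|Q|.
\]
The part of $f(D)\setminus D$ near $z^i$ has area $O(\epsilon^{\nu_i+2})$, and $|Q|=O(\epsilon^{-\nu_i})$ on it. Letting $\epsilon\to0$ gives $Q=0$, a contradiction.

In a two-dimensional family we get $\sum\nu_i\le2$, and the last assertion follows.
\end{proof}

The discriminant of the polynomial in \eqref{weier} is an irreducible germ. So each cycle of exact period $n$ and multiplier $1$ determines one local branch of $\Per_n(1)$, and hence one irreducible component.

\begin{proof}[Proof of Corollary \ref{arcs}]
Let $h\mapsto c(h)$ be the parametrization of an arc of period $n$. The map $P_{\overline{c(h)},c(h)}$ has a single parabolic cycle, with exact period $n$, multiplier $1$ and one petal. It is therefore a smooth point of $\Per_n(1)$. By \cite[Lemma 3.3]{Mu}, $h\mapsto(\overline{c(h)},c(h))$ extends to an injective holomorphic map from a strip around $\R$ into $\Per_n(1)$. An injective holomorphic map into a smooth curve has non-vanishing derivative.
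\end{proof}

\section{Limits of Periodic Rays}\label{limits}

From now on $n\geq2$, and $\theta=(\theta_j)_{j\in\Z/N}$ denotes a cycle of angles of exact period $N$. When its rays are smooth for $f$, we write $z_j$ for the landing point of $R_f(\theta_j)$.

\begin{lemma}[Hausdorff Limits]\label{raylimit}
Suppose that the rays of $\theta$ are smooth for $f$ and that $z_0$ is parabolic. Let $f_m\to f$, and let $L$ be a Hausdorff limit, in the sphere, of the closures $\gamma_m$ of $R_{f_m}(\theta_0)$. Then every point of $L\cap K(f)$ is $z_0$, or lies in a basin at $z_0$, or is a repelling fixed point of $F$. The last case does not occur if $f$ has an escaping critical point.
\end{lemma}

\begin{proof}
The set $L$ is connected and forward invariant under $F$, and $L\setminus K(f)=R_f(\theta_0)\cup\{\infty\}$.

Let $\alpha\subset\gamma_m$ be the arc from a point $w$, with $0<G(w)\le1$, to $f_m^{\circ N}(w)$. An iterate maps $\alpha$ into a fixed compact segment of the ray near $\infty$. Pull back a fixed Jordan neighborhood of this segment along the orbit of $\alpha$. The potential varies by a bounded factor on each pullback, so each critical point is met a bounded number of times, and the degree is bounded. Hence $\alpha$ has bounded hyperbolic diameter in a simply connected domain disjoint from $J(f_m)$. This gives
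\[
\operatorname{diam}\alpha\le C\operatorname{dist}(\alpha,J(f_m)).
\]
Since $J(f)\subset\liminf J(f_m)$, every point of $L\cap K(f)$ that is not fixed by $F$ lies in an $F$-invariant Fatou component $U$. In particular $L\cap J(f)$ is finite. The component $U$ is not attracting, because attracted points do not escape under perturbation. It is not a Siegel disk either, because $L$ would then contain invariant circles accumulating on all of $\partial U$. So $U$ is a parabolic basin.

Let $Y$ be the closure of the union of $R_f(\theta_0)$ and the basins at $z_0$. These basins have exact period $N$. We claim that $z_0$ is the only parabolic fixed point of $F$ in $Y$.

If each of their cycles contains just one critical point, counted with multiplicity, then $F$ has degree $2$ on each basin $U$. On $\overline U$ it is conjugate to a parabolic Blaschke product of degree $2$, so $z_0$ is its only fixed point on $\partial U$. This is the case when a critical point escapes.

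Otherwise there is a single cycle of $N$ basins, it contains both critical points, and all other cycles are repelling. If the boundary of one basin contained two points of the parabolic cycle, this would hold for every basin. The incidence graph of basins and parabolic points would have at most $2N$ vertices and at least $2N$ edges, so it would contain a loop. This gives a Jordan curve in $K(f)$ through two distinct Fatou components, which is impossible because $K(f)$ is full. The claim is proved.

It remains to show that $L\subset Y$. If not, choose a small $\epsilon$ such that no fixed point of $F$ has distance in $(0,\epsilon]$ from $Y$. Let $w_m$ be the first point of $\gamma_m$, starting from $\infty$, at distance $\epsilon$ from $Y$. A limit $w$ of the $w_m$ lies in $K(f)$ and is not fixed by $F$, so it lies in an $F$-invariant parabolic basin. Its $F$-orbit stays within $\epsilon$ of $Y$, and so converges to a parabolic fixed point in $Y$. This point is $z_0$. Thus $w\in Y$, a contradiction.
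\end{proof}

Let $W_\theta$ be the set of maps for which the rays of $\theta$ are smooth and land on a parabolic cycle of exact period $N$. The multiplier of this cycle is $1$. For $f\in W_\theta$, let $\A_\theta(f)$ be the irreducible component of $\Per_n(1)$ that this cycle determines.

\begin{corollary}[No Switching of Branches]\label{noswitch}
The function $\A_\theta$ is locally constant on $W_\theta$. If $f\in W_\theta$ has an escaping critical point, then the landing point of the ray $\theta_0$ is continuous at $f$, among the maps for which this ray is smooth.
\end{corollary}

\begin{proof}
A limit of landing points is a fixed point of $F$ in $L$. By Lemma \ref{raylimit} it equals $z_0$, provided that its multiplier is $1$ or that a critical point of $f$ escapes. In particular, the maps of $W_\theta$ near $f$ lie on the local branch determined by $z_0$, and their landing cycles determine germs contained in this branch.
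\end{proof}

We now describe combinatorially when $z_0$ can have period less than $N$. A chord is a \emph{$\theta$-chord at position $i$} if $\theta_i$ is one of its endpoints. Its other endpoint is then not periodic. To any other chord $x$ we attach the word $u(x)\in\{0,1\}^{\Z/N}$, where $u_j(x)=1$ exactly when $\theta_j$ lies in the plane of $x$ and in the arc $(x,x+1/d)$. A $\theta$-chord $x$ at position $i$ has two one-sided words $u(x^\pm)$, which differ exactly at $i$.

A \emph{proper period} is a divisor $k<N$ of $N$, required to be even in the biquadratic case. A word is \emph{primitive} if it has no proper period. We put
\[
\widehat u=\sum_j u_j\zeta^j,\qquad \zeta=e^{2\pi i/N}.
\]
Non-primitive words have $\widehat u=0$, and changing the letter at position $j$ changes $\widehat u$ by $\pm\zeta^j$.

\begin{lemma}[Satellite Criterion]\label{satellite}
Let $x=\{\theta_0,\theta_0'\}$ be a $\theta$-chord. Let $f_m\to f$, where $f_m$ has the chord $x$ at a critical point $c_m$ of potential tending to $0$. Assume that the rays of $\theta$ are smooth for $f$.
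\begin{enumerate}
\item The point $z_0$ is parabolic, and $c=\lim c_m$ lies in a basin $U$ at $z_0$.
\item Assume also that the other critical point of $f_m$ eventually maps to a ray of irrational angle. If $z_0$ has exact period $k<N$, then $u(x^+)$ or $u(x^-)$ has period $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{facts}(2), $z_0$ is not repelling. The point $c\in L\cap K(f)$ is critical, so by Lemma \ref{raylimit} it lies in a basin at $z_0$.

(2) Put $q=N/k$. For $0\le r<q$, pull back the crosscut of $f_m$ by $f_m^{\circ rk}$ along the ray $\theta_{-rk}$. The assumption on the other critical point ensures that no further critical point is met. We get pairwise disjoint crosscuts, each made of two rays $\theta_{-rk}$ and $\psi_r$ that end at a point $c_m^r$. Here $\psi_0=\theta_0'$, and no $\psi_r$ is periodic. Pass to a subsequence along which $\psi_r$ is constant, $c_m^r\to c^r$, and the closure of the ray $\psi_r$ below a fixed large potential converges to a continuum $L_r$. We have $f^{\circ rk}(c^r)=c$, so by Lemma \ref{raylimit} the point $c^r$ lies in a basin at $z_0$.

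We claim that $L_r$ avoids all the rays $R_f(\theta_j)$ and all the points $z_j$. The first assertion holds because these rays are smooth and $\psi_r\ne\theta_j$. For the second, suppose that points $w_m$ on the ray $\psi_r$ of $f_m$ tend to $z_j$. Let $w_m'$ be the point of the same potential on the ray $\theta_{-rk}$, so that $w_m$ and $w_m'$ have the same image under $f_m^{\circ(rk+1)}$. Any limit $w'$ of the $w_m'$ lies in $J(f)$, so it is fixed by $F$, by Lemma \ref{raylimit}. The periodic points $w'$ and $z_j$ have the same image under $f^{\circ(rk+1)}$, so they are equal. This iterate is injective near $z_j$, which forces $w_m=w_m'=c_m^r$. But $c^r\neq z_j$, and the claim follows.

Let $j\not\equiv0\pmod k$. The set $R_f(\theta_0)\cup\{z_0\}\cup U\cup L_0$ is connected. It avoids $z_j$ and the rays of $\theta$ that land there. So $x$ does not separate the angles of these rays.

Now let $v_0=\theta_0,v_1,\dots,v_{q-1}$ be the angles of the rays of $\theta$ that land at $z_0$, in cyclic order. Say that $U$ lies in the sector between $v_e$ and $v_{e+1}$, where $0\le e<q$. The map $f^{\circ k}$ rotates the rays and the basins at $z_0$ together. So if $\theta_{-rk}=v_l$, then $c^r$ lies between $v_{l+e}$ and $v_{l+e+1}$. By the claim, so does $\psi_r$. If $1\le e\le q-2$, the crosscuts starting from $v_0$ and $v_1$ would cross. Hence $e\in\{0,q-1\}$, and $x$ does not separate $v_1,\dots,v_{q-1}$. In one of the two words $u(x^\pm)$, the letter at position $0$ agrees with the letter of these angles. That word has period $k$.
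\end{proof}

\section{Constructing Connected Subsets of $\Per_n(1)$}\label{connect}

\begin{definition}[Edges]
An \emph{edge} of $\theta$ is a pair $(x,I)$, where $x$ is a $\theta$-chord and $I$ is a maximal interval of chords that are disjoint from $x$ and are not $\theta$-chords. The word $u(y)$, $y\in I$, is denoted by $u(I)$. The edge is \emph{primitive} if $u(I)$ has no proper period in common with either of the words $u(x^\pm)$.
\end{definition}

Let $\Lambda(x,I)$ be the set of limits of sequences $f(x,y_m,t_m,s_m)$ with $y_m\to y\in I$, $s_m\to s>0$ and $t_m\to0$. Such a limit has the chord $y$ at potential $s$, and its other critical point does not escape. So the rays of $\theta$ are smooth for it. If $y$ and $s$ are confined to compact intervals, the limits form a nested intersection of continua. Hence $\Lambda(x,I)$ is connected.

Suppose that the edge is primitive. If $z_0$ had period $k<N$ for some $f\in\Lambda(x,I)$, then $u(I)$ would have period $k$, because the crosscut $y$ avoids the closed rays of $\theta$. One of the words $u(x^\pm)$ would have period $k$ too, by Lemma \ref{satellite}, since we may take the $y_m$ irrational. Therefore $\Lambda(x,I)\subset W_\theta$. By Corollary \ref{noswitch}, $\A_\theta$ is constant on $\Lambda(x,I)$. We call its value the \emph{label} of the edge.

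A map of $W_\theta$ with an escaping critical point has only one parabolic cycle, with one petal. It is a smooth point of $\Per_n(1)$, so it lies on just one irreducible component.

\begin{lemma}[Escaping Maps Lie on Edges]\label{onedge}
Let $f\in W_\theta$ have an irrational chord $y$, and let its other critical point lie in the basin at $z_j$. Then $f\in\Lambda(x,I)$ for a primitive edge with $y\in I$ and with $x$ at position $j$.
\end{lemma}

\begin{proof}
Suppose that the rays of $\theta$ were smooth for all maps near $f$. By Corollary \ref{noswitch}, the ray $\theta_0$ would land at a root of the polynomial $w^2+\eta$ of \eqref{weier}. For $\eta\ne0$ this root is simple, so it is repelling and depends continuously on the map. By Theorem \ref{versal} this gives a continuous square root of $-\eta$ on a punctured disk, which is absurd.

So there are $f_m\to f$ for which a ray of $\theta$ ends at a critical point $c_m$. The map $f_m$ has a chord $y_m\to y$. For large $m$, neither the endpoints of $y_m$ nor their common image lie in $\theta$. Hence $c_m$ is the other critical point, and it carries a $\theta$-chord $x$, which we may take independent of $m$. Thus $f_m=f(x,y_m,t_m,s_m)$ with $t_m\to0$. By Lemma \ref{satellite}(1), $x$ is at position $j$.

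Suppose that $u(I)$ and, say, $u(x^+)$ have a common proper period $k$. Then $f$ is also a limit of maps $f(x_m,y_m,t_m,s_m)$ with generic $x_m$ decreasing to $x$. For these maps the rays $\theta_0$ and $\theta_k$ land together, by Lemma \ref{itin}. Corollary \ref{noswitch} gives $z_0=z_k$, a contradiction.
\end{proof}

A \emph{vertex} is a pair of distinct $\theta$-chords $x,y$ that are disjoint or, in the cubic case, have a common endpoint. The \emph{edges at the vertex} are the edges $(x,I)$ with $y\in\partial I$ and the edges $(y,I)$ with $x\in\partial I$. The next lemma is the key step.

\begin{lemma}[Crossing a Vertex]\label{vertex}
Let $x,y$ be a vertex. Assume that neither of the words $u(x^\pm)$ has a proper period in common with either of the words $u(y^\pm)$. Then all the edges at the vertex are primitive and have the same label.
\end{lemma}

\begin{proof}
The edges are primitive by definition. Let $(x,I)$ be one of them. Put $y(r)=y\pm\epsilon r^2$, with the sign and $\epsilon<1$ chosen so that $y(r)\in I$ for $0<r\le1$. The maps
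\[
g_{t,r}=f\big(x,\,y(r),\,t,\,\max(t,r)\big),\qquad 0<t\le1,\quad 0\le r\le1,
\]
depend continuously on $(t,r)$ by Lemma \ref{prescribe}. The set $\Lambda$ of their limits as $t\to0$ is a continuum. We claim that $\Lambda\subset W_\theta$.

Let $f=\lim g_{t_m,r_m}$ with $t_m\to0$ and $r_m\to r$. If $r>0$, then $f\in\Lambda(x,I)\subset W_\theta$. If $r=0$, no critical point of $f$ escapes, and all its rays are smooth. We may assume that $r_m>0$ and that $y(r_m)$ is irrational. Then Lemma \ref{satellite} applies to the chord $x$, and $z_0$ is parabolic.

Next, wring $g_{t_m,r_m}$ by
\[
\tau_m=\frac{y-y(r_m)}{\max(t_m,r_m)},\qquad |\tau_m|\le r_m\to0 .
\]
The new maps still converge to $f$, and they have exactly the chord $y$, at potential tending to $0$. The other critical point eventually maps to a ray whose angle is an integer multiple of $x+\tau_mt_m$. This number is irrational if $t_m$ is chosen generically. So Lemma \ref{satellite} applies to the chord $y$ as well. If $z_0$ had period $k<N$, then $k$ would be a period of one of $u(x^\pm)$ and of one of $u(y^\pm)$. This is excluded, and the claim follows.

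By Corollary \ref{noswitch}, $\A_\theta$ is constant on $\Lambda$. The set $\Lambda$ meets $\Lambda(x,I)$, and it contains the limits of $g_{t,0}=f(x,y,t,t)$ as $t\to0$. These limits are the same for all the edges at the vertex.
\end{proof}

Call a $\theta$-chord $x$ \emph{good} if both words $u(x^\pm)$ are primitive. Every vertex that involves a good chord satisfies the hypothesis of Lemma \ref{vertex}. This gives the following.

\begin{corollary}\label{good}
Let $x$ be good. All the edges $(x,I)$, and all the edges $(y,I)$ with $x\in\partial I$, are primitive and have the same label. We call it the label of $x$.
\end{corollary}

Finally, let $\A$ be any irreducible component of $\Per_n(1)$. It is unbounded, so it contains a map with an escaping critical point and a cycle $(z_j)$ of exact period $N$ and multiplier $1$. Wringing this map gives a path $(f_y)_{y\in\R}$ of smooth points of $\A$, where $f_y$ has the chord $y$. We call it a \emph{twist path}. We always index the cycle so that the non-escaping critical point lies in the basin at $z_0$.

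For any $y_1$, Lemma \ref{facts}(3) gives a cycle $\theta$ with $f_{y_1}\in W_\theta$ and with the ray $\theta_j$ landing at $z_j$. Let $I_\theta$ be the maximal interval around $y_1$ that contains no $\theta$-chord. For $y\in I_\theta$ the rays of $\theta$ are smooth, and their landing points move continuously, by Lemma \ref{facts}(2) and Corollary \ref{noswitch}. So they keep landing at the points $z_j$. By Lemma \ref{onedge},
\begin{equation}\label{twist}
\parbox{0.85\textwidth}{every irrational $y\in I_\theta$ lies in the interval $I$ of a primitive edge $(x,I)$ with label $\A$, where $x$ is at position $0$.}
\end{equation}
In particular, every component is the label of some edge.

\section{$\Per_n(1)$ of Cubic Polynomials}\label{seccubic}

Here $N=n$. Consider a twist path in $\A$. Let $D_y$ be the side of the crosscut of $f_y$ that contains the angles $(y,y+\frac13)$. It is mapped conformally onto the plane slit along the ray $3y$ from the escaping critical value to $\infty$. The \emph{kneading word} $\kappa$ has $\kappa_j=1$ exactly when $z_j\in D_y$. It does not depend on $y$, we have $\kappa_0=0$, and $\kappa=u(y)$ for $y\in I_\theta$. A \emph{run} is a maximal cyclic string of ones. A non-constant word with a unique longest run is primitive.

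The chord $x$ in \eqref{twist} is the unique chord with endpoint $\theta_0$ that is disjoint from $y$. It changes only when $y+\frac23$ passes $\theta_0$. We call the endpoints of $I_\theta$ \emph{walls}. The words of a wall at position $i$ are $\kappa$ and the word $\kappa'$ obtained by changing $\kappa_i$. By \eqref{twist} and Corollary \ref{good}, a good wall has label $\A$.

Conversely, any primitive edge $(x,I)$ gives a twist path in its label, through a map of $\Lambda(x,I)$. By Lemma \ref{satellite}(1), its kneading word is $u(I)$, re-indexed so that the position of $x$ becomes $0$.

\begin{lemma}\label{step1}
Every component $\A$ contains a twist path with primitive kneading word.
\end{lemma}

\begin{proof}
Take a twist path with $\kappa$ non-primitive, and any interval $I_\theta$. If both walls were at position $0$, then $I_\theta=(\theta_0,\theta_0+\frac23)$, and this interval contains $\theta_1$ or $\theta_1-\frac13$. So some wall $y$ is at a position $i\ne0$. Let $(x,I)$ be the edge of \eqref{twist} adjacent to $y$. It is primitive, and $\widehat{\kappa'}=\pm\zeta^i\neq0$. So Lemma \ref{vertex} applies to the vertex $x,y$. These chords are disjoint because $i\ne0$. The edge $(x,I')$ on the other side of $y$ has label $\A$ and primitive word $\kappa'$.
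\end{proof}

\begin{lemma}[Finding Good Chords]\label{step2}
Consider a twist path in $\A$ whose kneading word $\kappa$ is primitive and has at least two zeros. Let $\mu\geq1$ be the length of its longest run.
\begin{enumerate}
\item If $\kappa_1,\dots,\kappa_\mu$ are not all $1$, then there is a good chord with label $\A$, one of whose words has a run longer than $\mu$.
\item In any case, there is a good chord with label $\A$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with an observation. Let $I_\theta=(y_-,y_+)$ contain $0$. Since $\kappa=u(0)$, position $j$ begins a string of $\mu$ ones exactly when $\theta_j\in(0,3^{-\mu})$. Suppose that
\begin{equation}\label{early}
3y_+<3^{-\mu}.
\end{equation}
If the wall $y_+$ is at position $i$, then $\theta_{i+1}=3y_+$ begins a run of length $\mu$, and so $\kappa_i=0$. The word $\kappa'$ is non-constant and has a unique longest run, of length greater than $\mu$. So $y_+$ is a chord as required in (1).

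(1) Choose $j$ with $\kappa_j=0$ and $\kappa_{j+1}=\dots=\kappa_{j+\mu}=1$. For $y\in(-\frac13,0)$, the slit along the ray $3y$ avoids $\overline{D_y}$. So the inverse of $f_y|_{D_y}$ maps $D_y$ into itself. The set
\[
B_y=\{z:\ z,f_y(z),\dots,f_y^{\circ(\mu-1)}(z)\in D_y\}
\]
is therefore one side of a crosscut, with angles $3^{1-\mu}(y,y+\frac13)$. It contains $z_{j+1}$. Its closure contains neither critical value: one is on the slit, and the other is in the basin at $z_1\notin B_y$. Hence $f_y^{-1}(B_y)$ consists of three regions with disjoint closures, each bounded by a crosscut that moves continuously with $y$. Their angles are
\[
3^{-\mu}\big(y,y+\tfrac13\big)+\omega,\qquad \omega\in\big\{0,\tfrac13,\tfrac23\big\}.
\]
The point $z_j$ stays in the same region for all $y\in(-\frac13,0)$. For this region $\omega\neq0$, because $z_j\notin D_y$.

Suppose that $\omega=\frac13$, and choose $\theta$ with $0\in I_\theta$. Then $\theta_{j+1}\in(0,3^{-\mu})$. Looking at slightly negative $y$, we find $\theta_j=\frac13+\theta_{j+1}/3$. So $\theta_{j+1}/3$ is a $\theta$-chord, and \eqref{early} holds. If $\omega=\frac23$, the mirror argument applies: choose $\theta$ with $-\frac13\in I_\theta$ and use the wall $y_-$.

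(2) By (1), we may assume that $\kappa_1=\dots=\kappa_\mu=1$. Choose $\theta$ with $0\in I_\theta$, and put $\delta=\theta_1/3\in(0,3^{-\mu-1})$. If $y_+\le\delta$, then \eqref{early} holds and we are done.

Otherwise $\delta\in I_\theta$, and so $\theta_0=\delta+\frac23$. By \eqref{twist}, applied on either side of $\delta$, each of the $\theta$-chords $x_1=\delta+\frac13$ and $x_2=\delta+\frac23$ carries an edge with label $\A$. We are done if one of them is good, so suppose that neither is. Let $\ell_1,\ell_2$ be the words of $x_1,x_2$ that vanish at position $0$. Then $\widehat{\ell_1},\widehat{\ell_2}\in\{0,-1\}$. The three arcs of the chords $\delta,x_1,x_2$ partition the angles $\theta_j$ with $j\ne0$. Therefore
\[
\widehat\kappa+\widehat{\ell_1}+\widehat{\ell_2}+1=0,
\]
and $\widehat\kappa$ is real.

A wall at position $i$ that is not good has $\widehat\kappa=\pm\zeta^i$, so that $i\in\{0,n/2\}$. Since $\kappa_1=1$, we have $I_\theta\subset(\theta_1-\frac13,\theta_1)=(3\delta-\frac13,3\delta)$. The chords at position $0$ are $\delta\pm\frac13$, and they lie outside the closure of this interval. So if neither wall is good, both are at position $n/2$. Then $I_\theta$ has length at least $\frac13$, and must be all of $(\theta_1-\frac13,\theta_1)$. This gives $n/2=1$. But a primitive word of length $2$ has only one zero. Hence one of the walls is good.
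\end{proof}

\begin{proof}[Proof of Theorem \ref{cubic}]
The curve $\Per_1(1)$ consists of the maps $z+(z-w)^2(z+2w)$ with $w\in\C$, so it is irreducible. Let $n\ge2$, and let $\A$ be a component.

We first show that $\A$ contains a twist path whose kneading word has a single zero. If the path of Lemma \ref{step1} is not of this kind, then Lemma \ref{step2}(2) gives a good chord with label $\A$. Among all such chords, for all cycles $\theta$, choose $y$ so that the longest run occurring in its words has maximal length $\mu$. Let $\kappa$ be the word of $y$ with more ones. It has a run of length $\mu$.

Choose a position $j$ with $\kappa_j=0$. If $\kappa$ has at least two zeros, choose $j$ so that it is not followed by $\mu$ ones. This is possible because $\kappa$ is primitive. The angle $\theta_j$ lies outside $[y,y+\frac13]$. It differs from $y+\frac23$, because $3y$ has only one periodic preimage. So there is a $\theta$-chord $x$ at position $j$ that is disjoint from $y$. The edge $(x,I)$ with $y\in\partial I$ and $u(I)=\kappa$ has label $\A$, by Corollary \ref{good}. It gives a twist path in $\A$ whose kneading word is $\kappa$, indexed from $j$. If $\kappa$ had two zeros, Lemma \ref{step2}(1) would contradict the maximality of $\mu$. So $\kappa$ has a single zero.

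On such a twist path, choose $\theta$ with $-\frac19\in I_\theta$. Then $\theta_1,\dots,\theta_{n-1}$ lie in $(-\frac19,\frac29)$. As real numbers in this interval, they satisfy $\theta_{j+1}=3\theta_j$ for $1\le j\le n-2$. Writing $\theta_1=e/(3^n-1)$ with $e\in\Z\setminus\{0\}$, we get
\[
\theta_{n-1}=\frac{e\,3^{n-2}}{3^n-1}\in\Big(-\frac19,\frac29\Big).
\]
This forces $e=1$. So the cycle $\theta$ and its indexing do not depend on $\A$. Neither does the edge given by \eqref{twist} for $y$ near $-\frac19$. The label of this edge is $\A$, and hence there is only one component.
\end{proof}

\section{$\Per_n(1)$ of Biquadratic Polynomials}\label{secbiquad}

In this section $N=2n$, where $n\ge3$ is odd. Chords are diameters, and each plane contains $n$ of the $\theta$-chords.

\begin{lemma}\label{onelabel}
All the primitive edges of $\theta$ have the same label $\A(\theta)$.
\end{lemma}

\begin{proof}
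Two consecutive $\theta$-chords in one plane are at distinct positions $i,j$ of the same parity. Since $n$ is odd, $\zeta^i\neq\pm\zeta^j$. So among any three consecutive intervals between $\theta$-chords, at most one has $\widehat u=0$. Thus every interval with $\widehat u\ne0$ has a good endpoint, and both planes contain good chords. Two good chords in different planes form a vertex. By Corollary \ref{good}, all good chords therefore have the same label.

A primitive edge $(x,I)$ with $\widehat{u(I)}\ne0$ has this label, because $I$ has a good endpoint. If $\widehat{u(I)}=0$, then an adjacent interval $I'$ has $\widehat{u(I')}\neq0$. By Lemma \ref{vertex}, the edges $(x,I)$ and $(x,I')$ have the same label.
\end{proof}

\begin{lemma}[Linking Two Cycles]\label{link}
Let $x,y$ be irrational chords in different planes. Suppose that two cycles $\theta,\theta'$ have the same words $u(x)$ and $u(y)$, and that these two words have no common proper period. Then $\A(\theta)=\A(\theta')$.
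\end{lemma}

\begin{proof}
After exchanging $x$ and $y$ if necessary, we may assume that $\widehat{u(y)}\ne0$ or $\widehat{u(x)}=0$. Move $x$ until it first becomes a chord $x_0$ of one of the two cycles, say of $\theta$. The edge $(x_0,I)$ with $y\in I$ is primitive. This is clear if $\widehat{u(y)}\ne0$. If $\widehat{u(x)}=0$, then one word of $x_0$ is $u(x)$ and the other is primitive.

Let $f$ be a limit of maps $f(x_0,y,t_m,1)$ with $t_m\to0$. It is also a limit of maps $f(x_m,y,t_m,1)$ with $x_m$ strictly between $x$ and $x_0$. For these maps the rays $\theta_0$ and $\theta_0'$ land together, by Lemma \ref{itin}. Their landing point tends to the parabolic point $z_0$, by Corollary \ref{noswitch}. The rays of $\theta'$ are smooth for $f$, and by Lemma \ref{facts}(2) they cannot land on a repelling cycle. So they land on the only parabolic cycle of $f$. By Lemma \ref{onedge}, $f$ lies in $\A(\theta')$ as well as in $\A(\theta)$, and $f$ is a smooth point.
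\end{proof}

\begin{proof}[Proof of Theorem \ref{biquad}]
The curve $\Per_1(1)$ is the image of the irreducible curve $4vw=1$ under $(a,b)=(w-v^2,v-w^2)$. Let $n\ge3$. By \eqref{twist}, it suffices to show that $\A(\theta)$ does not depend on $\theta$.

Put $M=2^N-1$. Index $\theta$ so that $\theta_1=p/M$ is the smallest of the numbers $\theta_j\in(0,1)$. Then $p$ is odd. Written with $N$ binary digits, it begins with a longest cyclic string of zeros. Suppose that $p\ge3$, and let $\theta'$ be the orbit of $\theta_1'=(p+1)/M$, taken in the plane of $\theta_1$. Choose irrational numbers with
\[
\frac{p-1}M<\beta<\frac pM<\alpha<\frac{p+1}M.
\]
Let $x=\alpha/2$ in the plane of $\theta_0$, and $y=\beta/2$ in the plane of $\theta_1$.

Let $H_i$ be the arc of length $2^i/M$ from $\theta_{1+i}$ to $\theta'_{1+i}$. For $1\le i\le N-1$, write $p=2^{N-i}A+B$ with $0\le B<2^{N-i}$. Then $\theta_{1+i}=(2^iB+A)/M$ and $A\le(p-1)/2$. Hence
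\[
\frac pM\le\theta_{1+i}<\theta_{1+i}+\frac{2^i}M\le1+\frac{A+1}M\le1+\frac{p-1}M .
\]
For even $i$ the first inequality is strict, since $\theta$ has exact period $N$. So for $1\le i\le N-1$, the arc $H_i$ does not contain $\beta$, and it does not contain $\alpha$ if $i$ is even. It follows that $H_0,\dots,H_{N-2}$ contain no endpoint of the chord in their plane. The arc $H_{N-1}$ contains both endpoints of $x$, because its image covers $H_0$ twice. Thus $\theta$ and $\theta'$ have the same words $u(x)$ and $u(y)$.

Read from position $1$, the word $u(x)+u(y)$ is the complement of the binary expansion of $p-1$. This expansion is non-constant and has a unique longest cyclic string of zeros, so it has no proper period. In particular $\theta'$ has exact period $N$, and Lemma \ref{link} gives $\A(\theta)=\A(\theta')$.

The expansion of $p+1$ has a longer cyclic string of zeros than that of $p$. So after finitely many steps we reach a cycle with $p=1$. There are two such cycles, according to the plane that contains $1/M$. They are interchanged by the exchange of the two planes, which acts on parameters by $(a,b)\mapsto(b,a)$. This involution therefore interchanges their labels. Since $n$ is odd, the cycle of $1/(2^n-1)$ has exact period $N$ and is invariant under the exchange. Its label is invariant, and is one of these two. So the two labels coincide, and $\Per_n(1)$ is irreducible.

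Finally, the map $c\mapsto(\overline c,c)$ sends each parabolic arc of period $n$ of the tricorn to an infinite subset of $\Per_n(1)$. Such a subset is Zariski dense in the curve, which gives the last assertion.
\end{proof}

The proof of Lemma \ref{onelabel} uses that $n$ is odd, and the proof of Lemma \ref{raylimit} uses that there are only two critical points, counted with multiplicity. In $\F_d$ the multiplier of a cycle is $d^{2n}(\prod_j z_j)^{d-1}$, so $\prod_j z_j$ has $d-1$ possible values on $\Per_n(1)$. We leave the following cases open.

\begin{question}
\begin{enumerate}
\item Does $\Per_n(1)\subset\F_d$ have exactly $d-1$ irreducible components, for all $d$ and $n$?
\item Is $\Per_n(1)$ irreducible for quadratic rational maps, for all $n\geq3$?
\end{enumerate}
\end{question}

\end{document}
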